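# SIDON SETS AND REMEZ INEQUALITIES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that the logarithm of the modulus of every nonzero Fourier series with Sidon spectrum is integrable to all powers. We also show that, for Sidon spectra, the constant in the Zygmund–Mikheev theorem depends on a set only through its measure. Both facts come from a bounded Remez type inequality on the circle.

## 1. INTRODUCTION

A classical theorem of Zygmund [16] says that a lacunary trigonometric series cannot be small on a set of positive measure unless it is small in norm. Let $m$ be normalized Lebesgue measure on $\mathbb T:=\mathbb R/2\pi\mathbb Z$. For $\Lambda\subset\mathbb Z$ let $T(\Lambda)$ be the space of finite complex linear combinations of the $e^{i\lambda x}$, $\lambda\in\Lambda$. We write $\|p\|_q$ for the norm in $L^q(m)$ and put $\|p\|_A:=\sup_A|p|$. Throughout, $\Lambda$ is a *Sidon set* with constant $S$, that is,

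$$\sum_{\lambda\in\Lambda}|\hat p(\lambda)|\le S\|p\|_{\mathbb T},\qquad p\in T(\Lambda).\tag{1.1}$$

Hadamard sequences ($\lambda_{k+1}/\lambda_k\ge q>1$) and their finite unions are the simplest examples. Mikheev's extension [7] of Zygmund's theorem contains the following.

**Theorem.** *If $m(A)>0$, then $\|p\|_2^2\le c(\Lambda,A)\int_A|p|^2\,dm$ for all $p\in T(\Lambda)$.*

The constant here is not effective, and two questions arise. Can it be chosen to depend on $A$ only through $s=m(A)$? If so, does it grow slowly enough to make $\log|f|$ integrable for every nonzero $f\in L^2$ with spectrum in $\Lambda$?

Nazarov [9] obtained the constant $\exp(cs^{-2-\varepsilon})$ when every nonzero integer has a bounded number of representations $\lambda-\lambda'$. For Hadamard sequences he replaced the power of $1/s$ by a power of $\log(2/s)$, which gives logarithmic integrability ([10]; see the account in [12]). Nazarov, Nishry and Sodin [11] did the same for series with random signs.

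These proofs rely on thinness of the differences of the spectrum, which Sidon sets need not have. In $\{3^k\}\cup\{3^k+1\}$ the difference $1$ occurs infinitely often, and the differences of $\{3^k\}\cup\{3^k+k\}$ fill $\mathbb Z$. As far as we know, both questions have remained open for Sidon sets. We answer both affirmatively.

Borwein and Erdélyi [2] settled two problems on Müntz spaces with a *bounded* Remez type inequality, one whose constant depends on the measure of a set and not on the number of terms. Such an inequality controls the measure of exceptional sets, so several instances of it can be combined by intersecting sets.

Section 2 states an inequality of this kind for $T(\Lambda)$. Section 3 answers the two questions and shows that a power series with Sidon spectrum which is not in $H^2$ takes every value infinitely often. Section 4 treats products. The inequality is proved in Sections 5–7. The main new ingredients are Theorem 5.1, which says that the differences of a Sidon set are thin outside a graph of bounded degree, and Theorem 6.4, which controls cancellation along that graph.

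## 2. Bounded Remez type inequality for $T(\Lambda)$

For sums of a given length we have the Turán–Nazarov inequality [9]. If $P(v)=\sum_{j=1}^nc_je^{i\xi_jv}$ with real $\xi_j$, and $E$ is a subset of positive length of an interval $I$, then

$$\|P\|_I\le\bigl(C_0|I|/|E|\bigr)^{n-1}\|P\|_E,\tag{2.1}$$

where $C_0$ is absolute.

On the circle, Müntz's condition $\sum1/|\lambda|<\infty$ does not remove the dependence on $n$. It allows arbitrarily long arithmetic progressions, and $|1-e^{ikx}|^n\le1$ on a third of the circle. The Sidon condition does remove it.

**Theorem 2.1.** *There is a constant $c$, depending only on $S$, such that*
$$\|p\|_2\le\exp\bigl(c\log^{19}(2/s)\bigr)\,\|p\|_A$$
*whenever $p\in T(\Lambda)$ and $m(A)\ge s>0$.*

We do not claim that $19$ is the best exponent. It cannot be lowered below $2$. Indeed, choose $p$ with frequencies $2,4,\dots,2^n$, with $\|p\|_2=1$, and with a zero of order $n-1$ at $0$. Then $|p(x)|\le\sqrt n\,2^{-n(n-1)}$ for $|x|\le4^{-n}$.

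From now on $C$ denotes positive constants which depend only on $S$ and may change from line to line.

## 3. Logarithmic integrability

**Theorem 3.1.** *Suppose $f\in L^2$ has spectrum in $\Lambda$ and $\|f\|_2=1$. Then*
$$m\bigl(\{|f|<\exp(-c\log^{19}(2/s))\}\bigr)\le s,\qquad0<s\le1.\tag{3.1}$$
*Consequently $\int_A|f|^2dm\ge\exp(-C\log^{19}(2/m(A)))$ when $m(A)>0$, and $\|\log|f|\|_q\le Cq^{19}$ for $q\ge1$.*

*Proof.* For polynomials, (3.1) is a restatement of Theorem 2.1. In general, a subsequence of the normalized partial sums tends to $f$ almost everywhere, and Fatou's lemma applies. The second assertion follows on taking $s=m(A)/2$. The third follows by integrating (3.1) and the bound $m(\{|f|>e^u\})\le e^{-2u}$. □

For Hadamard sequences, the assertion below that every value is taken infinitely often is contained in Murai's solution [8] of Paley's conjecture.

**Theorem 3.2.** *Suppose $\Lambda\subset\{0,1,2,\dots\}$, $f(z)=\sum_{\lambda\in\Lambda}a_\lambda z^\lambda$ converges for $|z|<1$, and $\sum|a_\lambda|^2=\infty$. Then for every $w\in\mathbb C$ the Nevanlinna counting function satisfies*
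$$N(r,w)=\tfrac12\log\sum|a_\lambda|^2r^{2\lambda}+O(1),\qquad r\to1.$$
*In particular, $f$ takes every value infinitely often, and $\sum_{f(z)=w}(1-|z|)=\infty$, with multiplicities counted.*

*Proof.* The set $\Lambda\cup\{0\}$ is Sidon. Put $g_r(x):=f(re^{ix})-w$. By Theorem 3.1, $\int\log|g_r|\,dm=\log\|g_r\|_2+O(1)$. Now apply Jensen's formula. □

## 4. Products of Sidon spaces

Newman's question on products of Müntz polynomials, answered in [2], has the same answer for Sidon sets on the circle. The intersection argument below is that of [2, Theorem 4.1].

**Theorem 4.1.** *Let $\Lambda_1,\dots,\Lambda_k$ be Sidon sets with constant $S$, and let $p_j\in T(\Lambda_j)$. If $m(A)\ge s>0$, then*
$$\prod_{j=1}^k\|p_j\|_2\le\exp\bigl(ck\log^{19}(4k/s)\bigr)\,\|p_1\cdots p_k\|_A .$$
*If $A$ is also compact, these products are not dense in $C[A]$.*

*Proof.* Apply (3.1) to each factor, with $s/(2k)$ in place of $s$. Some point of $A$ avoids all $k$ exceptional sets, and the inequality follows.

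Now take a continuous $\varphi$ equal to $0$ on one subset of $A$ of positive measure and to $1$ on another. If products $p=p_1\cdots p_k$ tended to $\varphi$ uniformly on $A$, then $\prod\|p_j\|_2\to0$. Hölder's inequality would give $\int|p|^{2/k}dm\to0$, which is impossible. □

## 5. Differences of a Sidon set

In proving Theorem 2.1 we may assume that $\Lambda$ is finite and, after a translation, consists of positive integers. Rudin's inequality [14] states that

$$\|g\|_q\le C\sqrt q\,\|g\|_2,\qquad g\in T(\Lambda),\ q\ge2.\tag{5.1}$$

Since $g$ has mean zero, expanding the exponential gives

$$\int\exp(\operatorname{Re}g)\,dm\le\exp(C\|g\|_2^2).\tag{5.2}$$

Let $\mu_F$ be the normalized restriction of $m$ to $F$, and put $\hat\mu_F(d):=\int e^{idx}d\mu_F$. By Hölder's inequality,

$$\|h\|_{L^2(\mu_F)}\le e\|h\|_L\qquad\text{if }m(F)\ge e^{-L},\ L\ge2.\tag{5.3}$$

A *signed sum* of a finite set of integers is a combination of its elements with coefficients $0,\pm1$. The set is *quasi-independent* if no nontrivial signed sum vanishes.

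The next theorem may be viewed as a quantitative form of Déchamps-Gondim's observation [6] that the clusters of a Sidon set have bounded size.

**Theorem 5.1.** *There is an integer $K\ge2$, depending only on $S$, with the following property. Let $L\ge2$, let $F_1,\dots,F_n$ have measure at least $e^{-L}$, and let $\pi_i\ge0$ with $\sum\pi_i=1$. Then there is a graph $G$ on $\Lambda$, with all degrees less than $K$, such that*
$$\sum_{\{a,b\}\notin G}\ \sum_i\pi_i|\hat\mu_{F_i}(a-b)|^2\le CL^2 .$$
*The outer sum is over pairs of distinct elements of $\Lambda$.*

We need a weighted sampling lemma. The deletion of a maximal relation, and the assignment of each relation to a single weight class, are adapted from the work of Pisier [13] and Bourgain [3].

**Lemma 5.2.** *There is an absolute $\eta_0>0$ for which the following holds. Let $p_a>0$ and $0<\eta_a\le\eta_0$ for $a\in\Lambda$. Let $R$ contain each $a$ independently with probability $\eta_a$. Then one can choose a quasi-independent $\Gamma\subset R$ so that*
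$$\mathbb E\sum_{a\in R\setminus\Gamma}p_a\log(1/\eta_a)\le C\sum_a\eta_ap_a .$$

*Proof.* Define $k(a)\in\mathbb Z$ by $8^{-k(a)-1}<p_a\le8^{-k(a)}$, and let $\Lambda_j:=\{a:k(a)=j\}$. For $\nu\in\mathbb Z^\Lambda$ put $|\nu|_j:=\sum_{a\in\Lambda_j}|\nu_a|$.

Let $\mathcal R_j$ be the set of $\nu$ supported in $R$ such that $\sum\nu_aa=0$ and $|\nu_a|\le1$ on $\Lambda_j$. Call $\nu\in\mathcal R_j$ a *$j$-relation* if $|\nu|_k\le2^{j-k}|\nu|_j$ for all $k$. Choose a $j$-relation $\nu^j$, possibly zero, with $|\nu^j|_j$ maximal. Let $Z_j$ be the part of its support in $\Lambda_j$, and put $\Gamma:=R\setminus\bigcup_jZ_j$.

Suppose a nontrivial signed sum of $\Gamma$ vanishes, with coefficient vector $\nu$. Choose $j$ maximizing $2^j|\nu|_j$. Then $\nu$ is a $j$-relation whose support misses $Z_j$. Hence $\nu+\nu^j$ is a $j$-relation with $|\nu+\nu^j|_j>|\nu^j|_j$, a contradiction. So $\Gamma$ is quasi-independent.

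For $i\in\mathbb Z$ put $u_i:=8^{-i}2^{-|i|}$ and $r_i:=u_i/(1+u_i)$. The sum $C_1:=\sum_{i\ne0}2^{-i}\log(1/r_i)$ is finite. Take $\eta_0:=\min(1/4,e^{-4C_1})$ and define
$$Y_j:=\sum_{\nu\in\mathcal R_j}\ \prod_{a\in\Lambda_j}\eta_a^{-|\nu_a|/2}\prod_{a\notin\Lambda_j}r_{k(a)-j}^{|\nu_a|}.$$
The term $\nu=\nu^j$ alone gives
$$\log Y_j\ge\sum_{a\in Z_j}\Bigl(\tfrac12\log(1/\eta_a)-C_1\Bigr)\ge\tfrac14\sum_{a\in Z_j}\log(1/\eta_a).$$

To bound $\mathbb EY_j$, first fix the coordinates of $\nu$ outside $\Lambda_j$. The sum over the remaining coordinates is a Fourier coefficient of the nonnegative function $\prod_{a\in\Lambda_j}(1+2\sqrt{\eta_a}\cos ax)$. It is at most the mean of this function, and so at most $\exp(C\sum_{\Lambda_j}\eta_a)$ by (5.2). Summing over the outside coordinates contributes the factor $\prod_{a\notin\Lambda_j}(1+2\eta_au_{k(a)-j})$.

Jensen's inequality now yields
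$$\mathbb E\sum_{a\in Z_j}\log(1/\eta_a)\le C\sum_{a\in\Lambda}\eta_au_{k(a)-j}.$$
Multiply by $8^{-j}$ and sum over $j$, using $\sum_i8^iu_i=3$. □

*Proof of Theorem 5.1.* Give the pair $\{a,b\}$ the weight $w_{ab}:=\sum_i\pi_i|\hat\mu_{F_i}(a-b)|^2$. We first show that

$$\sum_{\{a,b\}\subset\Gamma}w_{ab}\le CL^2\quad\text{for every quasi-independent }\Gamma\subset\Lambda.\tag{5.4}$$

Let $\omega_a$, $a\in\Gamma$, be independent and uniform on the unit circle. The nonnegative kernel $\prod_a(1+\operatorname{Re}(e^{iax}\bar\omega_a))$ has mean $1$ in $x$ and mean $1$ in $\omega$. It therefore defines a contraction between the $L^q$ spaces, and it sends $\omega_a\bar\omega_b$ to $\frac14e^{i(a-b)x}$ for $a\ne b$. Bonami's inequality [1] gives $\|\sum_{a\ne b}c_{ab}\omega_a\bar\omega_b\|_q\le Cq\|c\|_{\ell^2}$ for $q\ge2$. So the same bound holds for $\sum_{a\ne b}c_{ab}e^{i(a-b)x}$. Take $c_{ab}=\overline{\hat\mu_{F_i}(a-b)}$, integrate against $\mu_{F_i}$, and use (5.3). This gives $\|c\|_{\ell^2}\le CL$, and (5.4) follows.

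Let $t_a$ be the $K$th largest weight of a pair containing $a$, or $0$ if there are fewer than $K$ such pairs. Let $G$ consist of the pairs with $w_{ab}>\max(t_a,t_b)$. Its degrees are less than $K$. Put
$$w'_{ab}:=\min\bigl(w_{ab},\max(t_a,t_b)\bigr),\qquad W:=\sum_{\{a,b\}}w'_{ab}.$$
Since $w'=w$ outside $G$, it suffices to show that $W\le CL^2$. Note that $\sum_bw'_{ab}\ge Kt_a$, so $\sum_at_a\le2W/K$.

Orient each pair away from an endpoint with the larger value of $t$. By random splitting, there is a partition $\Lambda=A\cup B$ such that the pairs oriented from $A$ to $B$ have total $w'$-weight $V\ge W/4$. Keep only these pairs, and let $v_a$, $v_b$ be the resulting weighted degrees. Discard vertices of degree zero, and apply Lemma 5.2 with
$$\eta_a=\alpha,\quad p_a=\beta v_a\quad(a\in A),\qquad\eta_b=\beta,\quad p_b=\alpha v_b\quad(b\in B).$$
The right side of its conclusion is $C\alpha\beta V$.

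For $a\in A$ let $X_a$ be the weight from $a$ to $R\cap B$. It is independent of $R\cap A$, has mean $\beta v_a$, and has variance at most $\beta t_av_a$. The weight inside $\Gamma$ is at least
$$\sum_{a\in\Gamma\cap A}\beta v_a-\sum_{b\in(R\setminus\Gamma)\cap B}v_b-\sum_{a\in R\cap A}|X_a-\beta v_a|.$$
By Lemma 5.2 and the Cauchy–Schwarz inequality, the expectation of this is at least
$$\alpha\beta V\Bigl(1-\frac C{\log(1/\alpha)}-\frac C{\alpha\log(1/\beta)}-\sqrt{\frac8{\beta K}}\Bigr).$$
Choose $\alpha$, then $\beta$, then $K$, all in terms of $S$, so that the bracket is at least $1/2$. Then (5.4) gives $\alpha\beta W/8\le CL^2$. □

## 6. The inequality on subspaces of large dimension

The first two lemmas use Chang's lemma [5] in the local form due to Sanders [15], together with Bourgain's choice of regular radii [4]. We include the proofs.

**Lemma 6.1.** *Let $F\subset B$, $m(F)\ge\alpha m(B)>0$, and $0<\varepsilon\le1$. Let $\Delta$ be a set of $l$ integers on which $|\hat\mu_F|\ge\varepsilon$. If $|\hat\mu_B|\le3^{-l}$ at every nontrivial signed sum of $\Delta$, then $l\le4\varepsilon^{-2}\log(2/\alpha)$.*

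*Proof.* Choose unimodular $\omega_d$ with $\omega_d\hat\mu_F(d)\ge\varepsilon$, and let $\Pi:=\prod_{d\in\Delta}(1+\frac\varepsilon2\operatorname{Re}(\omega_de^{idx}))$. Expanding gives $\int\Pi\,d\mu_B\le2$, so $\int\Pi\,d\mu_F\le2/\alpha$. Since $\log(1+u)\ge u-u^2$ for $|u|\le\frac12$, we also have $\int\log\Pi\,d\mu_F\ge l\varepsilon^2/4$. Apply Jensen's inequality. □

For the rest of this section put $\varepsilon:=1/(4K)$.

**Lemma 6.2.** *Let $L\ge2$ be an integer and $m(E)\ge e^{-L}$. There are sets $E=E_0\supset E_1\supset\dots\supset E_L$ with $m(E_L)\ge\exp(-CL^4)$ such that, for $j<L$,*
$$|\hat\mu_{E_j}(d)|\ge\varepsilon\quad\Longrightarrow\quad|e^{idx}-e^{idz}|\le e^{-L}\ \text{ for all }x,z\in E_{j+1}.$$

*Proof.* For finite $\Theta\subset\mathbb Z$ let $B(\Theta,\rho):=\{t:|e^{idt}-1|\le\rho\text{ for all }d\in\Theta\}$. By the pigeonhole principle its measure is at least $(\rho/8)^{|\Theta|}$ when $\rho\le1$. Put
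$$l:=\lceil8L/\varepsilon^2\rceil,\qquad\eta:=3^{-l}e^{-L}/8,\qquad\kappa:=e^{-C_2L},$$
where $C_2=C_2(S)$ is large.

We construct $B_j=B(\Theta_j,\rho_j)$ and $E_j\subset x_j+B_j$ so that
$$|\Theta_j|\le jl,\qquad(\kappa/2)^j\le\rho_j\le1,\qquad m(E_j)\ge2^{-j}e^{-L}m(B_j),$$
$$m\bigl(B(\Theta_j,(1+\kappa)\rho_j)\bigr)\le(1+\eta)\,m(B_j).\tag{6.1}$$
These conditions give the stated bound for $m(E_L)$. Start with $\Theta_0=\emptyset$ and $\rho_0=1$.

Given the $j$th stage, let $D:=\{d:|\hat\mu_{E_j}(d)|\ge\varepsilon\}$ and $D':=\{d:|\hat\mu_{B_j}(d)|>3^{-l}\}$. Let $\Delta$ be a maximal subset of $D$ having no nontrivial signed sum in $D'$. By Lemma 6.1, $|\Delta|<l$. By maximality, every element of $D$ is a signed sum of $\Delta$ plus an element of $D'$. Put $\Theta_{j+1}:=\Theta_j\cup\Delta$.

One of the radii $(1+\kappa)^i\kappa\rho_j/2$, $0\le i\le1/(2\kappa)$, satisfies (6.1) for $\Theta_{j+1}$. Otherwise we would have $(1+\eta)^{1/(2\kappa)}\le(8(2/\kappa)^L)^{Ll}$, which is false for large $C_2$. Call this radius $\rho_{j+1}$. It is at most $\kappa\rho_j$.

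If $t\in B_{j+1}$, then (6.1) shows that $B_j$ and $B_j+t$ differ in measure at most $2\eta\,m(B_j)$. Hence $|e^{idt}-1|\le2\eta3^l=e^{-L}/4$ for $d\in D'$. It follows that $|e^{idt}-1|\le l\kappa+e^{-L}/4\le e^{-L}/2$ for $d\in D$.

Finally, the function $x\mapsto m(E_j\cap(x+B_{j+1}))$ has mean $m(E_j)m(B_{j+1})$. By (6.1) it vanishes outside a set of measure $2m(B_j)$. So a suitable $x_{j+1}$ gives a set $E_{j+1}:=E_j\cap(x_{j+1}+B_{j+1})$ with all the required properties. □

For $g\in T(\Lambda)$ and $I\subset\Lambda$ write $g_I(x):=\sum_{a\in I}\hat g(a)e^{iax}$.

**Lemma 6.3.** *Let $L\ge\max(2,\log2K)$ be an integer and $m(E)\ge e^{-L}$. There are a set $F\subset E$ with $m(F)\ge\exp(-CL^4)$ and a partition $\mathcal P$ of $\Lambda$ such that:*

(a) *$|\hat\mu_F(a-b)|\ge1/2$ whenever $a$ and $b$ lie in the same part;*

(b) *for each $x\in F$ there is a subspace $V_x\subset T(\Lambda)$, of codimension at most $CL^9$, on which*
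$$\sum_{I\in\mathcal P}|g_I(x)|^2\le C\bigl(\|g\|_E^2+e^{-L/C}\|g\|_2^2\bigr).$$

*Proof.* Take the sets of Lemma 6.2 and put $F:=E_L$. For $0\le j\le L$, join $a$ to $b$ if $|\hat\mu_{E_i}(a-b)|\ge\varepsilon$ for some $i<j$. Let $\mathcal P_j$ be the partition into connected components. Thus $\mathcal P_0$ consists of singletons, and the partitions grow coarser. If $a$ and $b$ are connected by a path of at most $K$ such edges, then
$$|e^{i(a-b)(z-x)}-1|\le Ke^{-L}\le\tfrac12,\qquad x,z\in E_j.\tag{6.2}$$
In particular, $|\hat\mu_{E_j}(a-b)|\ge\frac12$ and $|\hat\mu_F(a-b)|\ge\frac12$.

Suppose $a$ lies in a part of $\mathcal P_L$ with more than $K$ elements. Then $|\hat\mu_F(a-b)|\ge\frac12$ for at least $K$ elements $b\ne a$. By Theorem 5.1 applied to $F$, there are at most $CL^8$ such $a$. We require $\hat g$ to vanish at these points, make them singletons in $\mathcal P$, and ignore them from now on. All remaining parts have at most $K$ elements. On the remaining points we take $\mathcal P:=\mathcal P_{L-1}$, and (a) holds.

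Fix $x\in F$ and $j<L$. Pick $a_I\in I$ for each $I\in\mathcal P_j$, and set
$$h(z):=\sum_{I\in\mathcal P_j}g_I(x)e^{ia_I(z-x)}.$$
We claim that
$$\|g-h\|_{L^2(\mu_{E_j})}\le CL^6e^{-L}\|g\|_2 .\tag{6.3}$$

Let $\Delta$ be a maximal quasi-independent subset of $\{a-a_I:a\in I\in\mathcal P_j\}$. Lemma 6.1 with $B=\mathbb T$ gives $|\Delta|\le CL^4$. Each $a-a_I$ is a signed sum $\sum_{d\in\Delta}\epsilon_{a,d}\,d$. With $\varphi_d(z):=e^{id(z-x)}-1$ we therefore have
$$g(z)=\sum_I\sum_{a\in I}\hat g(a)e^{iax}e^{ia_I(z-x)}\prod_{d\in\Delta}\Bigl(1+\mathbf 1_{\epsilon_{a,d}=1}\,\varphi_d(z)+\mathbf 1_{\epsilon_{a,d}=-1}\,\overline{\varphi_d(z)}\Bigr).$$
Expand the product. The term without any $\varphi_d$ is $h$. Every other term is a monomial in the $\varphi_d,\overline{\varphi_d}$ times an element of $T(\Lambda)$ of $L^2$ norm at most $\sqrt K\|g\|_2$. By (5.1) and (5.3), this element has norm at most $CL^2\|g\|_2$ in $L^2(\mu_{E_j})$. By (6.2), the suprema of the monomials on $E_j$ sum to at most $(1+2Ke^{-L})^{|\Delta|}-1\le CL^4e^{-L}$. This proves (6.3).

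Now put
$$S_j:=\sum_{I\in\mathcal P_j}|g_I(x)|^2,\qquad U_j:=\sum_{I\in\mathcal P_j\setminus\mathcal P_{j+1}}|g_I(x)|^2 .$$
The quantity $\|h\|^2_{L^2(\mu_{E_j})}$ is the Hermitian form with matrix $(\hat\mu_{E_j}(a_I-a_J))$, evaluated at the vector $(g_I(x)e^{-ia_Ix})_I$. The diagonal contributes $S_j$. Let $G$ be the graph that Theorem 5.1 gives for $E_j$, and split the other entries into three groups.

- The entries outside $G$ form a Hermitian matrix with at most $CL^8$ eigenvalues of modulus above $\frac14$. After imposing $CL^8$ linear conditions on $g$, they contribute at most $S_j/4$ in modulus.
- The entries on $G$ of modulus less than $\varepsilon$ contribute at most $K\varepsilon S_j=S_j/4$.
- The other entries on $G$ join parts which merge in $\mathcal P_{j+1}$. They contribute at most $KU_j$.

Let $V_x$ be defined by all these conditions, for all $j<L$. On $V_x$, (6.3) gives
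$$S_j\le2KU_j+\delta,\qquad\delta:=4\|g\|_E^2+Ce^{-L}\|g\|_2^2 .\tag{6.4}$$

Put $T_j:=\sum_{j\le i<L}U_i$. Each part occurring in $T_j$ is a union of at most $K$ parts of $\mathcal P_j$. Each part of $\mathcal P_j$ lies in at most $K$ of the parts occurring in $T_j$, since their sizes increase strictly. Hence $T_j\le K^2S_j$, and (6.4) yields
$$T_j\le2K^3(T_j-T_{j+1})+K^2\delta .$$
It follows that $T_j\le(1-\frac1{2K^3})^jT_0+K^2\delta$, where $T_0\le K^2\|g\|_2^2$. Since $S_{L-1}\le2KT_{L-1}+\delta$, this proves (b). □

**Theorem 6.4.** *Let $N\ge1$ and $m(E)\ge e^{-N}$. Every subspace $U\subset T(\Lambda)$ of dimension $n\ge CN^9$ contains a function $g\ne0$ with $\|g\|_2\le e^{CN}\|g\|_E$.*

*Proof.* Let $L:=\lceil C_3N\rceil$, where the large constant $C_3=C_3(S)$ is chosen at the end. Apply Lemma 6.3 to $E$, remove the resulting set $F$, and repeat until more than half of $E$ is covered. We obtain finitely many disjoint sets $F_i$ with union $E'$. Each $x\in E'$ has a partition $\mathcal P(x)$, depending only on the $F_i$ containing $x$, and a subspace $V_x$.

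Apply Theorem 5.1 to the $F_i$, with $\pi_i=m(F_i)/m(E')$. Let $\mathcal N(a)$ consist of $a$ and its neighbours, so that $|\mathcal N(a)|\le K$. Let $Z(x)$ be the set of $a$ whose part in $\mathcal P(x)$ is not contained in $\mathcal N(a)$. By Lemma 6.3(a), $\int|Z(x)|\,d\mu_{E'}\le CL^8$.

Choose $k:=K2^K$ independent points $x_1,\dots,x_k$ with distribution $\mu_{E'}$. Given $0<\sigma<1$, call $a$ *degenerate* if some square submatrix of $(e^{ibx_j})_{b\in\mathcal N(a),\,j\le k}$ has determinant of modulus less than $\sigma$.

Such a determinant is a trigonometric polynomial in at most $K$ variables. It has at most $K!$ terms, with distinct frequencies and coefficients $\pm1$. Apply (2.1) along the lines in an integer direction that separates these frequencies. This shows that the determinant has modulus less than $\sigma$ on a set of Haar measure at most $C_0\sigma^{1/K!}$. The density of $\mu_{E'}$ is at most $2e^N$. So for $\sigma=e^{-CN}$, with $C$ independent of $C_3$, each $a$ is degenerate with probability at most $1/100$.

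Let $q_a$ be the sum of $|\hat g(a)|^2$ over an orthonormal basis of $U$, so that $\sum_aq_a=n$. By Markov's inequality we can fix the points so that
$$\sum_{a\text{ degenerate}}q_a\le n/10,\qquad\sum_j|Z(x_j)|\le CL^8 .$$
Let $U'$ consist of the $g\in U\cap\bigcap_jV_{x_j}$ whose coefficients vanish on $\bigcup_jZ(x_j)$. If $n\ge CL^9$, then $\dim U'\ge n/2$. Averaging over an orthonormal basis of $U'$, we find $g\in U'$ with $\|g\|_2=1$ and
$$\sum_{a\text{ degenerate}}|\hat g(a)|^2\le1/5 .$$

Suppose $a$ is not degenerate and $\hat g(a)\ne0$. Its parts $I_j(a)\in\mathcal P(x_j)$ are all subsets of $\mathcal N(a)$, so one and the same set occurs for at least $K$ indices $j$. Cramer's rule gives
$$|\hat g(a)|^2\le C\sigma^{-2}\sum_j|g_{I_j(a)}(x_j)|^2 .$$
Sum over these $a$. For each $j$, every part is counted at most $K$ times, so Lemma 6.3(b) gives
$$\tfrac45\le C\sigma^{-2}\bigl(\|g\|_E^2+e^{-L/C}\bigr).$$
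If $C_3$ is large, this forces $\|g\|_E\ge\sigma/C$. □

## 7. Proof of Theorem 2.1

We follow Nazarov's scheme of small shifts, approximate spectrum and spreading [9, 11], with Theorem 6.4 as the input.

Let $p\in T(\Lambda)$, $\|p\|_2=1$, and $E_y:=\{|p|\le y\}$. Fix $N\ge1$. Let $M:=\lceil C_4N^9\rceil$, where $C_4=C_4(S)$ is large. In particular, Theorem 6.4 applies to sets of measure at least $e^{-N}/2$ and subspaces of dimension $M+1$. We shall prove that

$$0<y<\tfrac12,\quad m(E_y)\ge e^{-N}\quad\Longrightarrow\quad m(E_{e^{CM}y})\ge\Bigl(1+\frac1{32M}\Bigr)m(E_y).\tag{7.1}$$

Since measures are at most $1$, (7.1) can be applied at most $64MN$ times in succession. Hence $m(E_y)\ge e^{-N}$ forces $y\ge\exp(-CM^2N)\ge\exp(-CN^{19})$, which is the theorem.

*Step 1: small shifts.* Write $E:=E_y$, $s:=m(E)$, and $\psi(v):=m(E\setminus(E-v))$. The function $\psi$ is continuous, even and subadditive. It vanishes at $0$ and has mean $s(1-s)$.

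Since $y<\frac12$, inequality (5.1) with $q=4$ gives $1-s\ge1/C\ge1/(2M)$. So there is a least $\tau>0$ with $\psi(\tau)=s/(2M)$. Put $t_0:=\tau/M$ and $\nu:=\sum_\lambda|\hat p(\lambda)|^2\delta_\lambda$.

For $0<t\le t_0$ the set $\bigcap_{j=0}^M(E-jt)$ has measure at least $s/2$, and all the shifts $p(\cdot+jt)$, $0\le j\le M$, are bounded by $y$ on it. Either these shifts are linearly dependent, or Theorem 6.4 applies to their span. In both cases there is a polynomial $Q$ of degree at most $M$, with coefficient vector of Euclidean norm $1$, such that
$$\int|Q(e^{i\lambda t})|^2d\nu(\lambda)\le e^{CM}y^2 .\tag{7.2}$$

Reflect the zeros of $Q$ into the closed unit disc, keeping $|Q|$ unchanged on the circle. The leading coefficient then has modulus at least $2^{-M}$. Dividing by it and multiplying by powers of the variable, we obtain (7.2), with a larger $C$, for a monic polynomial of any prescribed degree $l\ge M$.

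*Step 2: the approximate spectrum.* Put $\rho(u):=\min(1,t_0|u|)$. We find distinct integers $\xi_1,\dots,\xi_l$, with $l<2M$, such that
$$\int\prod_{j=1}^l\rho(\lambda-\xi_j)^2\,d\nu(\lambda)\le e^{CM}y^2 .\tag{7.3}$$
If $p$ has fewer than $M$ terms, take its frequencies.

Otherwise let $D_l(t)$ be the Gram determinant of the functions $e^{ij\lambda t}$, $0\le j<l$, in $L^2(\nu)$. Step 1 gives $D_{l+1}(t)\le e^{CM}y^2D_l(t)$ for $l\ge M$. Heine's formula reads
$$l!\,D_l(t)=\int\prod_{j<k}|e^{i\xi_jt}-e^{i\xi_kt}|^2\,d\nu(\xi_1)\cdots d\nu(\xi_l).$$
Let $H_l$ be the same integral with $\rho(\xi_j-\xi_k)^2$ as the factors. Then $H_M>0$. For $u\ne0$ we have the elementary estimates
$$|e^{iut}-1|\le2\rho(u)\quad(0<t\le t_0),\qquad\frac1{t_0}\int_0^{t_0}\log|e^{iut}-1|\,dt\ge\log\rho(u)-2 .$$

Average the inequality $D_{2M}(t)\le(e^{CM}y^2)^MD_M(t)$ over $0<t\le t_0$. Use the first estimate on the right, and the second with Jensen's inequality on the left. We get $H_{2M}\le(e^{CM}y^2)^MH_M$, with a larger $C$.

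Hence there is a least $l\in[M,2M)$ with $H_{l+1}\le e^{CM}y^2H_l$, and $H_l>0$ for this $l$. The ratio $H_{l+1}/H_l$ is an average of the left side of (7.3) over $l$-tuples of distinct frequencies. This proves (7.3).

*Step 3: local approximation.* By the Müntz–Szász distance formula, the distance from $e^{i\lambda v}$ to the span of the $e^{i\xi_jv}$ in $L^2((0,\infty),t_0^{-1}e^{-v/t_0}dv)$ is
$$\prod_j\frac{|\lambda-\xi_j|}{|\lambda-\xi_j+i/t_0|}\le\prod_j\rho(\lambda-\xi_j).$$
Let $\Phi_\lambda$ be the nearest element of the span, and put $P_x(v):=\sum_\lambda\hat p(\lambda)e^{i\lambda x}\Phi_\lambda(v)$. This is an exponential sum in $v$ with fewer than $2M$ terms. Since $e^{-v/t_0}\ge e^{-M}$ on $[0,\tau]$, Parseval's identity and (7.3) give
$$\int_{\mathbb T}\frac1\tau\int_0^\tau|p(x+v)-P_x(v)|^2\,dv\,dm(x)\le e^{CM}y^2 .$$

Let $b(x)$ be the proportion of $v\in[0,\tau]$ with $|p(x+v)-P_x(v)|>y_1$. Since $s\ge e^{-M}$, we can choose $y_1=e^{CM}y\ge y$ so that $\int b\,dm\le s/(100M)$.

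*Step 4: spreading.* Suppose $|P_x|\le2y_1$ on a subset $X$ of $[0,\tau]$ of relative measure $\delta$. Then $|P_x|\le e^{CM}y_1$ on a set of relative measure at least $\min(1,2\delta)$. For $\delta>\frac14$ this is immediate from (2.1). For $\delta\le\frac14$, consider the maximal dyadic subintervals in which $X$ has density above $\frac14$. They cover almost all of $X$, the density in each is at most $\frac12$, and (2.1) applies on each.

Let $d(x)$ be the proportion of $v\in[0,\tau]$ with $x+v\in E$. We may take $\delta\ge d(x)-b(x)$. Hence $|p(x+v)|\le e^{CM}y$ for a proportion of $v$ at least
$$\min(1,2d)-3b\ge d+d(1-d)-3b .$$
Integrating in $x$ gives
$$m(E_{e^{CM}y})\ge s+\int d(1-d)\,dm-\frac{3s}{100M}.$$

Subadditivity gives $\psi(\tau)\le2\psi(u)+2\psi(\tau/2-u)$ for $0\le u\le\tau/2$. Therefore
$$\int d(1-d)\,dm=\frac2{\tau^2}\int_0^\tau(\tau-u)\psi(u)\,du\ge\frac1\tau\int_0^{\tau/2}\psi(u)\,du\ge\frac{\psi(\tau)}8=\frac s{16M}.$$
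Since $\frac1{16}-\frac3{100}>\frac1{32}$, this proves (7.1) and the theorem. □
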